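\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\BS}{BS}

\begin{document}

\title[Almost actions and switching rules]{Almost actions of graphs of free groups\\ and\\ switching rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups is flexibly stable in permutations if and only if it does not contain $F_2\times\ZZ$. We also find in this class a hyperbolic group which is flexibly stable but not stable. Both proofs treat a finite action as a tiling governed by switching rules.
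\end{abstract}

\keywords{Stability in permutations, graphs of groups, switching rules, expanders.}

\maketitle

\section{Introduction}

Let $\Gamma=\langle S\mid\mathcal R\rangle$ be a finitely presented group and let $F$ be the free group on $S$. By an {\em $F$-set} we mean a finite set $V$ with a right action of $F$. Its {\em edges} are the triples $(x,s,xs)$ with $x\in V$ and $s\in S$. For two $F$-sets, $\dist(V,V')$ is the number of triples which are edges of exactly one of them. We write $\supp w$ for the set of points moved by $w$, and call $\sum_{r\in\mathcal R}|\supp r|$ the {\em defect} of $V$. The $\Gamma$-sets are the $F$-sets of defect $0$.

Suppose that for every $\eps>0$ there is $\delta>0$ such that every $F$-set $V$ of defect at most $\delta|V|$ is contained, as a set, in a $\Gamma$-set $V'$ satisfying one of the conditions below. Then $\Gamma$ is called:
\begin{itemize}
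\item {\em very flexibly stable}, if all but $\eps|V|$ edges of $V$ are edges of $V'$;
\item {\em flexibly stable}, if $\dist(V,V')\leq\eps|V|$;
\item {\em stable}, if $\dist(V,V')\leq\eps|V|$ and $|V'|=|V|$.
\end{itemize}
These properties do not depend on the presentation, since a change of presentation alters defects and distances by bounded factors.

Finite groups \cite{GR}, abelian groups \cite{AP}, polycyclic groups and the Baumslag--Solitar groups $\BS(1,n)$ \cite{BLT}, and virtually free groups \cite{LL} are stable; see also \cite{AP2} for amalgams over finite subgroups. O. Becker and A. Lubotzky \cite{BL} showed, by deleting one point from an action, that infinite sofic Kazhdan groups are not stable, and they introduced the two flexible notions for this reason. Whether flexible stability is really weaker than stability has, to our knowledge, not been decided in the literature. N. Lazarovich, A. Levit and Y. Minsky \cite{LLM} proved by hyperbolic geometry that closed orientable surface groups are flexibly stable. In the opposite direction, A. Ioana \cite{I} proved that $F_2\times\ZZ$ is not even very flexibly stable, where $F_n$ denotes the free group of rank $n$.

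Let $\Cc$ be the class of fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups. It contains the infinite surface groups, the Baumslag--Solitar groups and $F_2\times\ZZ$, so both behaviours occur in it. Among its one-ended hyperbolic members, only the surface groups seem to have been treated. This leaves out, for instance, the double of a free group along a general word.

A finite action of a group in $\Cc$ is assembled from finite actions of the vertex groups, much as a closed surface is assembled from polygons in the work of J.-R. Chazottes, J.-M. Gambaudo and F. Gautero on tilings \cite{CGG}. The pieces fit when a system of counting equations, the switching rules, is satisfied. We shall see how to restore these rules by adding few pieces, and why the addition cannot always be avoided. This gives the following two results.

\begin{theo}\label{main}
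For a group $\Gamma$ in $\Cc$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is flexibly stable;
\item[(ii)] $\Gamma$ is very flexibly stable;
\item[(iii)] $\Gamma$ has no subgroup isomorphic to $F_2\times\ZZ$.
\end{itemize}
In particular every hyperbolic group in $\Cc$ is flexibly stable. For such a group, $\delta$ can be taken to be a constant times a power of $\eps$.
\end{theo}

\begin{theo}\label{second}
There is a hyperbolic group in $\Cc$ which is flexibly stable and is not stable.
\end{theo}

\section{The switching rules}

\noindent $\bullet$ {\bf Switching rules for tilings:} Let us recall where the terminology comes from. In \cite{CGG}, a finite family of polygons with colored sides gives a linear system, which says that each kind of side is used as often from the left as from the right. A non-negative integer solution can be glued into a closed surface with cone points. The polygons tile the plane exactly when these singularities can be made arbitrarily sparse, the reason being that a sparse set is invisible, at any fixed scale, from most tiles. Aperiodic families show that sparse singularities cannot always be removed. Stability asks whether they can be removed from an action.

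We borrow this language and this analogy, but we use no statement of \cite{CGG}. Counting equations of the same kind appear in D. Wise's work on subgroup separability in $\Cc$ \cite{W} and, for finite edge groups, in \cite{LL}. The difficulty with infinite edge groups is that there are infinitely many equations, and that one singular point can change the length of a cycle by any amount.

\medskip
\noindent $\bullet$ {\bf Switching rules for actions:} Let $\Gamma$ be in $\Cc$. From now on $F$ is the free product of the vertex groups and $S$ is a basis of $F$. If we adjoin to $F$ a stable letter for every edge, including the edges of a maximal tree, we obtain the free product of $\Gamma$ with a free group. Free factors which are free groups affect none of the properties in Theorem \ref{main}, so we ignore them, together with the edges whose group is trivial. After absorbing conjugators into the stable letters, we are left with a group
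\begin{equation}\label{G}
G=\big\langle S,\ t_e\ (e\in I)\ \big|\ t_e^{-1}w_{i(e)}^{\alpha_e}t_e=w_{j(e)}^{\beta_e}\ (e\in I)\big\rangle .
\end{equation}
Here $I$ is finite, the exponents are non-zero, and the words $w_1,\dots,w_m$ are {\em independent}: they are non-trivial and cyclically reduced, none is a proper power, and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$. We assume $m\geq1$, since otherwise $G$ is free.

Think of an $F$-set as a collection of tiles whose sides are the cycles of the $w_i$. Its action extends to $G$ if and only if it satisfies the {\em switching rules}: for every $e$, the permutations $w_{i(e)}^{\alpha_e}$ and $w_{j(e)}^{\beta_e}$ have the same number of cycles of each length.

\medskip
\noindent $\bullet$ {\bf Strands:} An {\em $S$-graph} is a directed graph with edges labeled by $S$, in which each vertex has at most one incoming and one outgoing edge with each label. Write $w_i=w_{i,0}\cdots w_{i,\ell_i-1}$ as a product of letters, and put
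\[
k=\ell_1+\dots+\ell_m .
\]
A {\em position} is a triple $(x,i,a)$ made of a vertex $x$, a {\em color} $i\in\{1,\dots,m\}$ and a {\em phase} $a\in\ZZ/\ell_i\ZZ$. Whenever $xw_{i,a}$ is defined, there is a {\em step} of color $i$ and phase $a$ from $(x,i,a)$ to $(xw_{i,a},i,a+1)$. This step {\em crosses} the corresponding edge. Each edge is crossed by at most $k$ steps.

Positions and steps form a graph whose components we call {\em strands}. A finite strand is a {\em circuit} if it is closed and an {\em arc} otherwise; an arc may be a single position. The {\em degree} of a finite strand is its number of positions of phase $0$. In an $F$-set, the circuits of color $i$ and degree $d$ correspond to the cycles of $w_i$ of length $d$.

\begin{lemma}\label{overlap}
In the Cayley tree of $F$, each strand runs along a geodesic line, and two distinct strands have fewer than $2k$ edges in common.
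\end{lemma}

\begin{proof}
The strands of color $i$ correspond to the cosets $x\langle w_i\rangle$, and follow the axes of the elements $xw_ix^{-1}$. Suppose that the axes of $u=xw_ix^{-1}$ and $v=yw_j^{\pm1}y^{-1}$ share a segment of length $\ell_i+\ell_j$, the sign being chosen so that $u$ and $v$ translate it in the same direction. Then $uv$ and $vu$ agree on its first vertex, so $u$ and $v$ commute. Neither is a proper power, hence $u=v$ and $i=j$. The sign is $+$, because no non-trivial element of $F$ is conjugate to its inverse. Thus $x^{-1}y$ centralizes $w_i$ and lies in $\langle w_i\rangle$.
\end{proof}

\section{Surgery on strands}

Fix a prime $q\geq5$. In this section the constants implied by $O(\cdot)$ depend only on $S$, the words $w_i$ and $q$, and in Lemma \ref{cut} on $g$. We describe two operations and then combine them.

\medskip
\noindent {\bf Cutting strands:}

\noindent Deleting an edge cuts every strand which crosses it, and a strand can only be repaired with its original length if a long enough piece of it is removed. We therefore need cuts which come in clusters along all strands at once.

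\begin{lemma}\label{cut}
Let $g\geq1$ be an integer and $0<\eps\leq1$. Let $V$ be an $F$-set in which at most $m\eps^{2k+3}|V|$ steps are declared {\em singular}. There are an $S$-graph $Y$, obtained by deleting $O(\eps|V|)$ edges from $V$, and a union $K$ of strands of $Y$, such that:
\begin{itemize}
\item[(a)] no step of $Y$ is singular;
\item[(b)] $K$ contains every circuit of $Y$, and all but $O(\eps|V|)$ positions;
\item[(c)] the $g$ steps of $V$ which follow the end of an arc of $K$ are non-singular and lead to positions outside $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $R=\lceil\eps^{-k-1}\rceil$. Divide each circuit with at least $R$ steps into intervals of between $R$ and $2R$ steps, the {\em long blocks}. Each remaining circuit is a {\em short block}. Divide also each circuit with at least $R^2$ steps into intervals of between $R^2$ and $2R^2$ steps, the {\em stretches}.

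Declare the blocks {\em free} independently with probability $\eps$. An edge is a {\em candidate} if some step crosses it and all the steps which cross it lie in free blocks. Let $X$ be the number of steps of a given stretch which cross a candidate. Then $\mathbb EX\geq\eps^kR^2$. The indicator of each step depends on at most $k$ blocks, so it is independent of all but at most $2k^2R$ of these indicators. Hence $\operatorname{Var}X\leq2k^2R\,\mathbb EX$, and Chebyshev's inequality gives
\[
\mathbb P\big(X<\eps^kR^2/2\big)\leq\frac{8k^2}{\eps^kR}\leq 8k^2\eps .
\]
Call the stretch {\em poor} when $X<\eps^kR^2/2$. Fix an outcome in which only $O(\eps|V|)$ of the $k|V|$ steps lie in free blocks or poor stretches.

Let $D$ be initially the set of candidates, and call a step {\em cut} if it crosses $D$. As long as some long block has between $1$ and $g$ cut steps, remove the edges crossed by these steps from $D$. No block is treated twice, so at most $gk^2|V|/R$ steps cease to be cut. A stretch which is not poor and ends up with no cut step has lost a proportion at least $\eps^k/4$ of its steps in this way. Therefore the stretches with no cut step contain $O(\eps|V|)$ steps in all.

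Let $Y_0$ be $V$ with the final set $D$ deleted. Note that $|D|=O(\eps|V|)$. A strand of $Y_0$ with more than $8R^2$ steps has at least half of them in stretches with no cut step. So these strands contain $O(\eps|V|)$ positions. Call an arc of $Y_0$ {\em inner} if it lies in a short block, or lies within a long block between two cut steps of that block. Inner arcs lie in free blocks, so they also contain $O(\eps|V|)$ positions. An arc which is not inner ends at the first cut step of a long block. This block has at least $g+1$ cut steps, so the next $g$ positions lie on inner arcs.

Obtain $Y$ from $Y_0$ by deleting the edges crossed by singular steps. Discard the inner arcs, the strands of $Y_0$ which cross one of these edges, and the arcs for which one of the next $g$ steps is singular. Let $K$ be the union of the remaining strands of $Y_0$. They are strands of $Y$, they include all its circuits, and (a) and (c) hold. Apart from inner arcs we have discarded $O(\eps^{2k+3}|V|)$ strands. Those with at most $8R^2$ steps contain $O(\eps|V|)$ positions, and the longer ones were counted above.
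\end{proof}

\noindent {\bf Reconnecting strands:}

\noindent We shall reconnect arcs by permuting edges inside copies of an auxiliary tile. To control the effect on the other strands we only use permutations of order dividing $q$.

\begin{lemma}\label{factor}
There is $n_0\geq2$ such that every even permutation of a finite set with at least $q$ elements is a product of $n_0$ permutations whose cycles have length $1$ or $q$.
\end{lemma}

\begin{proof}
Write the permutation as a product of two involutions. If both are odd, split off a transposition from each. We get at most three even factors, each an involution or a product of two transpositions. For each factor there is a partition into invariant sets of size at most $4$ on which it is even. Merge these into sets of size between $q$ and $2q+2$. On each of them the factor is a product of a bounded number of $q$-cycles, since $q$-cycles generate the alternating group. All the sets can be treated simultaneously.
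\end{proof}

Put $h=10k$. For $s\in S$, let $e_s$ be the edge $(1,s,s)$ of the Cayley tree. Let $u$ be a step crossing $e_s$, of color $i$ and phase $a\in\{0,\dots,\ell_i-1\}$. Number the steps of its strand so that $u$ has number $0$. The {\em ports} of $u$ are the edges crossed by the steps with numbers
\[
jh\ell_i-a,\qquad 1\leq j\leq n_0 .
\]
These steps have phase $0$. Let $M_s$ consist of $e_s$ and the ports of all the steps crossing $e_s$. The strands through $e_s$ diverge well before their ports, and a geodesic through two ports follows one of these strands for at least $2k$ edges. Lemma \ref{overlap} therefore gives:
\begin{itemize}
\item[$(*)$] The edges listed in $M_s$ are distinct. The strand of $u$ crosses $e_s$ and each port of $u$ exactly once, and crosses no other edge of $M_s$. A strand which does not cross $e_s$ has at most one step crossing $M_s$.
\end{itemize}

We regard a finite quotient of $F$ as an $F$-set through right multiplication. The next lemma is a prime power version of Wise's omnipotence theorem \cite{W}, and the proof is in the same spirit.

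\begin{lemma}\label{tile}
There are a power $L>n_0h$ of $q$ and finite quotients $E,E_1,\dots,E_m$ of $F$ with the following properties. In $E$, every $w_i$ has order $L$ and $(*)$ holds for every $s$. In $E_i$, the word $w_i$ has order $qL$ and the other words have order $L$.
\end{lemma}

\begin{proof}
If $x\langle w_i\rangle\neq y\langle w_i\rangle$, then $[x^{-1}y,w_i]\neq1$, and the two cosets remain distinct in any quotient where this commutator survives. Since $F$ is residually a finite $q$-group, it has a finite $q$-group quotient $Q$ in which the edges of each $M_s$, and the finitely many strands crossing them, remain distinct. The steps crossing the image of an edge are the images of the steps crossing that edge. So $(*)$ holds in $Q$, and in every quotient of $F$ through which $F\to Q$ factors. Let $o_j$ be the order of $w_j$ in $Q$.

Fix $i$, a step $u$ of color $i$ crossing some $e_s$, and $r\geq1$. In the wreath product $H=(\ZZ/q^r\ZZ)\wr(\ZZ/q\ZZ)$, let $\xi$ be the cyclic shift and put $\xi'=\xi^{-1}\cdot(1,-1,0,\dots,0)$. Then $\xi$ and $\xi'$ have order $q$, while $\xi\xi'$ has order $q^r$. Let $F$ act on $Q\times H$ as follows. It acts as usual on $Q$. The second coordinate is multiplied on the right by $\xi$ or by $\xi'$ when the first or the second port of $u$ is crossed in the direction of the strand of $u$, and by the inverse in the opposite direction.

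By $(*)$, the circuits above the circuit of $u$ have degree $q^ro_i$, and every other circuit, of color $j$ say, has degree $o_j$ or $qo_j$. Given powers $L_1,\dots,L_m$ of $q$, all at least $q|Q|$, a disjoint union of $m$ such $F$-sets therefore gives each $w_i$ the order $L_i$. The permutation group induced by $F$ on this union maps onto $Q$. Suitable choices of the $L_i$ give $E$ and the $E_i$.
\end{proof}

Let $Y$ be a finite $S$-graph with $|Y|$ vertices and $|S||Y|-b$ edges. For each color $i$, add to the arcs of that color $n_i\geq0$ formal symbols of degree $0$, called {\em blanks}. Arrange all the arcs and blanks of color $i$ into cyclic sequences, called {\em chains}. The {\em degree} of a chain is the sum of $L+\deg A$ over its members $A$.

\begin{lemma}\label{reconnect}
Assume that $Y$ has at least $q$ isolated vertices and that, for each color, the total number of chains and circuits of $Y$ of even degree is even. Then $Y$ is a subgraph of an $F$-set with $|Y|+O(b+\sum n_i)$ points whose circuits are:
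\begin{itemize}
\item[(a)] the circuits of $Y$;
\item[(b)] for each chain, one circuit of the same color and degree, which runs through its arcs in the given order;
\item[(c)] circuits of degree $L$ or $qL$.
\end{itemize}
In \textup{(b)}, if an arc ending at phase $a\in\{0,\dots,\ell_i-1\}$ is immediately followed by an arc starting at phase $a'\in\{1,\dots,\ell_i\}$, then the two are $L\ell_i+a'-a$ steps apart.
\end{lemma}

\begin{proof}
Complete $Y$ to an $F$-set on the same vertices by adding $b$ new edges. For each new edge $(x,s,y)$ take a copy of $E$, and exchange the terminal vertices of this edge and of the edge $e_s$ of the copy. By $(*)$, a strand which crossed the new edge now makes a full turn around the circuit of the corresponding step $u$ of the copy, and then goes on as before. For each blank of color $i$ take one more copy of $E$, leave it unchanged, and select in it the circuit of one step $u$ of color $i$ crossing some $e_s$. In the initial completion we are free to let each generator either fix or exchange two given isolated vertices. So we may assume that every generator, and hence every $w_i$, is now an even permutation.

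In each inserted or selected circuit, call {\em junction} the portion from the first port of $u$ to the last. There are at least $q$ junctions of each color. Along the circuits which contain junctions, these alternate with the arcs and the blanks, a blank being identified with the rest of its selected circuit. Define two permutations of the junctions of color $i$. The first, $\kappa_i$, sends the junction preceding an arc or a blank to the junction following it. The second, $\pi_i$, sends the junction following a member of a chain to the junction preceding the next member.

The cycles of $\kappa_i$ correspond to the present circuits containing junctions, and those of $\kappa_i\pi_i$ to the chains. These two families have the same total degree. Their numbers of members of even degree have the same parity: this follows from the hypothesis, because $w_i$ is even and $L$ is odd. Hence their cardinalities have the same parity, and $\pi_i$ is even.

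Write $\pi_i=\pi_{i,1}\cdots\pi_{i,n_0}$ as in Lemma \ref{factor}. The $j$-th port of a junction $J$ of color $i$, oriented along $J$, reads the letter $w_{i,0}$ and goes from a vertex $x_J$ to a vertex $y_J$. Redirect it so that it goes from $x_J$ to $y_{J\pi_{i,j}}$. Doing this for all $i$, $j$ and $J$ gives an $F$-set containing $Y$.

A strand which enters $J$ now leaves through $J\pi_i$, after the same number of steps as before. This produces the circuits in (b). The first port comes $h\ell_i-a$ steps after an arc ending at phase $a$. An arc starting at phase $a'$ comes $(L-h)\ell_i+a'$ steps after the start of the junction preceding it. The sum of these numbers is the stated distance.

Any other circuit which crosses a redirected port lies in a copy of $E$ and, by $(*)$, has exactly one such crossing. For given $i$ and $j$, and a given color and phase of this crossing, there is one such circuit for each junction of color $i$. These circuits are merged along the cycles of $\pi_{i,j}$, so they yield circuits of degree $L$ or $qL$. The remaining circuits are unchanged.
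\end{proof}

Call an $F$-set $U$ {\em plain} if all its circuits have degree $L$ or $qL$. Let $v(U)\in\ZZ^m/\ZZ(1,\dots,1)$ be the class of the vector which counts the circuits of degree $qL$ of each color. Let $\mathbf e_i$ be the class of the $i$-th basis vector.

\begin{lemma}\label{balance}
For each $i$ there is a plain $F$-set $U_i$ with $v(U_i)=\mathbf e_i$.
\end{lemma}

\begin{proof}
The values of $v$ form a monoid. It contains the positive multiples $v(E_i)$ of the $\mathbf e_i$. As $\sum\mathbf e_i=0$, it contains a subgroup of finite index, so it is a group. Take $q$ copies of $E$, each with a selected circuit of color $i$ as above. Redirect the first ports by a $q$-cycle $\gamma$, and the second ports by either $\gamma$ or $\gamma^{-1}$. Both results are plain. The selected circuits merge in the first case and stay apart in the second, and the other circuits have the same degrees in both. So $\mathbf e_i$ is a difference of two values of $v$.
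\end{proof}

Together, the two operations show that the sides of the tiles can be prescribed, up to extra sides which are the same for all colors.

\begin{theo}\label{open}
Let $0<\eps\leq1$, let $V$ be an $F$-set, and let $\sigma_1,\dots,\sigma_m$ be even permutations of $V$ such that $\sigma_i$ differs from $w_i$ at no more than $\eps^{2k+3}|V|$ points. Then there are an $F$-set $V'$ with underlying set $V\sqcup Z$, a permutation $\zeta$ of $Z$ whose cycle lengths are powers of $q$, and permutations $c_1,\dots,c_m$ of $V'$, such that
\[
c_i^{-1}w_ic_i=\sigma_i\sqcup\zeta\ \text{ on }V',\qquad \dist(V,V')=O(\eps|V|),\qquad|\supp c_i|=O(\eps|V|).
\]
\end{theo}

\begin{proof}
If $\sigma_i=w_i$ for all $i$ there is nothing to do, so we assume $\eps|V|\geq1$. Let $\tau$ be the permutation of the positions of $V$ which follows the steps, except that the step arriving at $(xw_i,i,0)$ is diverted to $(x\sigma_i,i,0)$. The cycles of $\tau$ of color $i$ correspond to those of $\sigma_i$. Call a step singular if $\tau$ does not follow it, and apply Lemma \ref{cut} with $g=(2L+2)k$.

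The circuits of $Y$ are cycles of $\tau$. Every other cycle of $\tau$ either misses $K$, or consists of arcs of $K$ separated by {\em gaps} of at least $g$ positions. We enlarge $Y$ to an $S$-graph $Y'$ by adding the following components.
\begin{itemize}
\item For each cycle of $\tau$ missing $K$, of color $i$ and with $d$ positions of phase $0$, a circle reading $w_i^d$. By Lemma \ref{overlap} it carries exactly one circuit, which has color $i$ and degree $d$.
\item For each gap, of color $i$ and with $d\geq2L+2$ positions of phase $0$, a path reading $w_i^{d-2L-1}$. Its {\em main arc} runs along its whole length and has degree $d-2L$.
\item Between $q$ and $q+L$ isolated vertices, so that $|Y'|\equiv|V|\pmod L$.
\end{itemize}
The graph $Y'$ has $O(\eps|V|)$ new vertices and $O(\eps|V|)$ missing edges, hence $O(\eps|V|)$ arcs.

Each cycle of $\tau$ with gaps defines a chain, in which its arcs alternate with the main arcs attached to its gaps. The degrees of these chains and of the circuits of $Y'$ are, in color $i$, exactly the cycle lengths of $\sigma_i$. Put all the other arcs of color $i$ in one {\em residual} chain. If $Y'$ has $N_i$ arcs of color $i$, this chain has degree $|Y'|-|V|+LN_i$, which is a positive multiple of $L$ and is $O(\eps|V|)$. By inserting $O(\eps|V|)$ blanks, we make the degrees of the $m$ residual chains equal to one and the same power of $q$.

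Since $\sigma_i$ is even and $q$ is odd, Lemma \ref{reconnect} applies. It creates $O(\eps|V|)$ circuits of type (c). By adding $O(\eps|V|)$ copies of the sets $U_i$ of Lemma \ref{balance}, whose circuits we also count as being of type (c), we make the number of those of degree $qL$ independent of the color. Let $V'$ be the resulting $F$-set and $Z=V'\setminus V$. As $V'$ contains $Y$, we have $\dist(V,V')=O(\eps|V|)$.

Consider a gap with $d$ positions of phase $0$, between an arc ending at phase $a$ and an arc starting at phase $a'$. Along $\tau$ these arcs are $d\ell_i+a'-a$ steps apart. In $V'$ their distance is
\[
(L\ell_i+\ell_i-a)+(d-2L-1)\ell_i+(L\ell_i+a'),
\]
which is the same number. Hence the identity of $K$ extends to an injection $\iota$ from the positions of $V$ to those of $V'$, which preserves colors and phases and carries $\tau$ to the steps of $V'$.

The circuits of color $i$ outside the image of $\iota$ are the residual circuit and those of type (c). Their total degree is $|Z|$, so their list of degrees does not depend on $i$. Let $\zeta$ be a permutation of $Z$ with these cycle lengths. Define $c_i^{-1}$ on $V$ by $\iota(x,i,0)=(xc_i^{-1},i,0)$, and on $Z$ by matching the cycles of $\zeta$ with the remaining cycles of $w_i$. Then $c_i^{-1}w_ic_i=\sigma_i\sqcup\zeta$, and $c_i$ fixes $x$ whenever $(x,i,0)\in K$.
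\end{proof}

\section{Reduction to cyclic vertex groups}

Replace each word $w_i$ in \eqref{G} by a generator $p_i$:
\[
P=\big\langle p_1,\dots,p_m,\ \bar t_e\ (e\in I)\ \big|\ \bar t_e^{\,-1}p_{i(e)}^{\alpha_e}\bar t_e=p_{j(e)}^{\beta_e}\ (e\in I)\big\rangle .
\]
This group acts on $\QQ$ by the affine maps
\begin{equation}\label{affine}
x\cdot p_i=x+1,\qquad x\cdot\bar t_e=(\beta_e/\alpha_e)\,x .
\end{equation}
Choose the prime $q\geq5$ so that it divides no exponent. The same formulas then define an action on $\ZZ/q^r\ZZ$ for every $r$. So the set $Z$ of Theorem \ref{open} carries an action of $P$ in which every $p_i$ acts as $\zeta$.

\begin{lemma}\label{reduction}
If the three conditions of Theorem \ref{main} are equivalent for $P$, then they are equivalent for $G$.
\end{lemma}

\begin{proof}
Suppose that permutations of a finite set are related by
\begin{equation}\label{dictionary}
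w_i=c_i\,p_i\,c_i^{-1},\qquad t_e=c_{i(e)}\,\bar t_e\,c_{j(e)}^{-1}.
\end{equation}
Then each relator of $G$ acts as a conjugate of the corresponding relator of $P$, so the two defects are equal. Since (i) always implies (ii), the lemma follows from three claims.

\medskip
\noindent {\bf Claim 1}: {\it If $P$ is flexibly stable, so is $G$.}

\noindent {\it Proof of Claim 1:} Let $V$ have defect at most $\delta|V|$ for $G$. We may assume that the defect is not zero, so $\delta|V|\geq1$. Let $p_i$ act as $w_i$ and $\bar t_e$ as $t_e$. There is a $P$-set $V_1\supset V$ at distance at most $\eta|V|$, where $\eta\geq\delta$ tends to $0$ with $\delta$.

For each vector of signs of $(p_1,\dots,p_m)$ which occurs in some finite $P$-set, fix one such $P$-set once and for all. By adding one of them to $V_1$, we make all the $p_i$ even. Let $F$ act trivially on $V_1\setminus V$. Now $p_i$ differs from $w_i$ at $O(\eta|V|)$ points of $V_1$. Apply Theorem \ref{open} with $\sigma_i=p_i$, extend the action of $P$ to $Z$, and define the $t_e$ by \eqref{dictionary}. We obtain a $G$-set $V'\supset V$ with
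\begin{equation}\label{rate}
\dist(V,V')=O\big(\eta^{1/(2k+3)}|V|\big).
\end{equation}

\medskip
\noindent {\bf Claim 2}: {\it If $G$ is very flexibly stable, so is $P$.}

\noindent {\it Proof of Claim 2:} Let $V$ have defect at most $\delta|V|$ for $P$. Replacing $V$ by two copies of itself, we may assume that the $p_i$ are even. Let $F$ act trivially, and apply Theorem \ref{open} with $\sigma_i=p_i$ and $\eps=1$. Extend the $p_i$ and $\bar t_e$ to $Z$, and define the $t_e$ by \eqref{dictionary}. Then $|V'|=O(|V|)$, and $V'$ has defect at most $\delta|V|$ for $G$.

There is a $G$-set $V''\supset V'$ which has all but $\eta|V|$ of the edges of $V'$, where $\eta$ tends to $0$ with $\delta$. Extend the $c_i$ to $V''$ by the identity and solve \eqref{dictionary} for $p_i$ and $\bar t_e$. This makes $V''$ a $P$-set which has all but $O(\eta|V|)$ of the edges of $V$.

\medskip
\noindent {\bf Claim 3}: {\it $G$ contains $F_2\times\ZZ$ if and only if $P$ does. Moreover, if $P$ is free then $G$ is hyperbolic, and if $G$ is hyperbolic then $P$ embeds in a hyperbolic group.}

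\noindent {\it Proof of Claim 3:} Let $G'$ be the fundamental group of the graph of groups with two vertices $F$ and $P$, and with $m$ edges identifying $w_i$ with $p_i$. The change of generators \eqref{dictionary} shows that $G*F_m\cong G'*F_1$, so we may work with $G'$, which contains $P$.

In the Bass--Serre tree of $G'$, two edges meeting at a vertex of type $F$ have stabilizers with trivial intersection, by Lemma \ref{overlap}. So no element $z\neq1$ fixes a path of three edges. If $z$ has an axis, its centralizer acts faithfully on it by translations and is cyclic. Otherwise the centralizer preserves the bounded subtree fixed by $z$, and so fixes a vertex. Hence any subgroup $F_2\times\ZZ$ is conjugate into a vertex group, which must be $P$.

Finally, a finite acylindrical graph of hyperbolic groups with quasiconvex edge groups has a hyperbolic fundamental group \cite{BF}. This applies to $G'$ when $P$ is free.
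\end{proof}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{reduction} it is enough to establish the equivalence for $P$. Consider the graph with vertices $1,\dots,m$ and edge set $I$. The group $P$ is the free product of a free group and of one group $B$ for each component of this graph. Each $B$ is a {\em generalized Baumslag--Solitar group}, that is, the fundamental group of a finite graph of infinite cyclic groups. The action \eqref{affine} is faithful on the vertex groups, so its kernel $N_B$ in $B$ is free. The quotient $B/N_B$ is metabelian.

\medskip
\noindent $\bullet$ {\bf Suppose that $P$ does not contain $F_2\times\ZZ$.}

\noindent Let $p$ generate a vertex group of $B$ and let $x\in N_B$. All vertex stabilizers are commensurable, so $x^{-1}p^\alpha x=p^\beta$ for some non-zero $\alpha$ and $\beta$. The action \eqref{affine} shows that $\alpha=\beta$. Thus any two elements of $N_B$ commute with a common non-trivial power of $p$. If $N_B$ were not abelian, this would produce a subgroup $F_2\times\ZZ$.

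So $B$ is a finitely generated solvable group of cohomological dimension $1$ or $2$. Such a group is $\ZZ$ or $\BS(1,n)$ \cite{Gi}, and is stable \cite{BLT}. A free product of stable groups is stable, since the factors can be corrected separately. Hence $P$ is stable.

If $G$ is hyperbolic, Claim 3 excludes the groups $\BS(1,n)$, so $P$ is free. We can then take $\eta=O(\delta)$ in \eqref{rate}, which gives the last assertion of the theorem.

\medskip
\noindent $\bullet$ {\bf Suppose that $P$ contains $F_2\times\ZZ$.}

\noindent Then so does one of the factors $B$. Assume that $P$ is very flexibly stable. Its free factor $B$ has the same property. Moreover $B$ is sofic, being an extension of a free group by an amenable quotient \cite{ES}. It follows, as in \cite{GR}, that $B$ is residually finite: a non-trivial element moves most points of a good sofic approximation, and hence some point of its correction.

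A residually finite generalized Baumslag--Solitar group is solvable or unimodular \cite[Corollary 7.7]{L2}, and a unimodular one has a subgroup $F_n\times\ZZ$ of finite index \cite[Proposition 2.6]{L1}. So $B$ has such a subgroup, with $n\geq2$. Very flexible stability passes to subgroups of finite index \cite[Lemma 3.3]{I}, and it fails for $F_n\times\ZZ$ when $n\geq2$ \cite{I}. This contradiction completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{second}}

We delete one point from an action, as in \cite{BL}, and show that every nearby $F$-set of that size violates the switching rules. The left and right multiplications and the local correction used below are adapted from work on locally testable codes \cite{DELLM} and on expanding complexes \cite{KKL}.

\medskip
\noindent $\bullet$ {\bf The group.}

\noindent Put $n=164$ and $\lambda=n^{-3}$. By \cite{LPS} there are an integer $d$ and arbitrarily large finite groups $V$, each with a symmetric generating set $g_1,\dots,g_d$ not containing $1$, whose averaging operator has norm at most $\lambda$ on the functions of mean zero. Let $F$ be free on $S=\{a_1,\dots,a_d,b_1,\dots,b_d\}$, and let it act on $V$ by
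\[
x\cdot a_\nu=xg_\nu,\qquad x\cdot b_\nu=g_\nu^{-1}x .
\]
On $V$, every $a_\nu$ commutes with every $b_{\nu'}$. Let $s$ be uniform in any one of the four families $(a_\nu)$, $(a_\nu^{-1})$, $(b_\nu)$, $(b_\nu^{-1})$. For subsets $X,X'$ of size at most $\lambda|V|$, the spectral bound gives
\begin{equation}\label{mixing}
\mathbb E_s|Xs\cap X'|\leq\lambda\sqrt{|X||X'|}+\frac{|X||X'|}{|V|}\leq\lambda\big(|X|+|X'|\big).
\end{equation}

Let $\gamma_r$ be the counterclockwise boundary of the union of the squares $[i,i+1]\times[j,j+1]$ with $|i|+|j|\leq r$, with a chosen base vertex. It is a simple closed path of length $8r+4$ which turns at every vertex. By rotational symmetry, the four shapes of corner occur equally often. Give an index in $\{1,\dots,d\}$ to each of its $2r+1$ columns and $2r+1$ rows. Read $a_\nu^{\pm1}$ when the path crosses a column of index $\nu$ to the right or to the left, and $b_\nu^{\pm1}$ when it crosses a row of index $\nu$ upwards or downwards. Let $W_r$ be the set of words so obtained. Distinct choices of indices give distinct words, and all of them act trivially on $V$. The words of $W_0$ have length $4$ and those of $W_{20}$ have length $n$.

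The words of $W=W_0\cup W_{20}$ are independent. Indeed, each word determines its path up to translation. A proper power would not trace a simple closed path. The inverse of a word traces a clockwise path. A non-trivial cyclic permutation moves the base vertex, and no non-zero translation preserves $\gamma_r$. Pick $w_1\in W$ and put
\[
G=\big\langle S,\ t_w\ \big|\ t_w^{-1}w_1t_w=w\quad(w\in W,\ w\neq w_1)\big\rangle .
\]
The associated group $P$ is free. So $G$ is hyperbolic by Claim 3, and flexibly stable by Theorem \ref{main}. The switching rules imply that, in every $G$-set,
\begin{equation}\label{rule}
\mathbb E_{w\in W_0}|\supp w|=\mathbb E_{w\in W_{20}}|\supp w| .
\end{equation}

\noindent $\bullet$ {\bf Suppose that $G$ is stable.}

\noindent The set $V$ is a $G$-set on which the $t_w$ act trivially. Delete one point, and let each generator skip it. The result has bounded defect. So, as $|V|\to\infty$, there are $G$-sets $V'\subset V$ with $|V'|=|V|-1$ and $\dist(V,V')=o(|V|)$.

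Let $f\colon V\to V'$ be any map. For $s\in S^{\pm1}$ put
\[
f_s(x)=f(xs)s^{-1},\qquad B_s=\{x\in V: f_s(x)\neq f(x)\},\qquad\rho=\mathbb E_{s\in S^{\pm1}}|B_s| .
\]
Thus $f_s(x)$ is the value of $f(x)$ suggested by the neighbor $xs$. Call the edge from $x$ to $xs$ {\em bad} if $x\in B_s$. This does not depend on its orientation, and there are $2d\rho$ bad edges. Let $\pi_x$ be the distribution of $f_s(x)$ for $s$ uniform in $S^{\pm1}$, and put $\theta(x)=1-\pi_x(f(x))$. Then $\sum_x\theta(x)=\rho$.

Start with the identity of $V'$, extended arbitrarily to $V$, for which $\rho=o(|V|)$. Whenever $\pi_x(y)>2/3$ for some $y\neq f(x)$, replace $f(x)$ by $y$. There are $4d$ edges at $x$ and none is a loop, so this lowers $\rho$ by at least $2/3$. After $o(|V|)$ replacements we reach a map $f$ such that
\begin{equation}\label{minimal}
\rho=o(|V|),\qquad|f(V)|=|V|-o(|V|),\qquad\pi_x(y)\leq2/3\ \text{ for all }y\neq f(x).
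\end{equation}
All the sets to which we apply \eqref{mixing} below have size $o(|V|)$, and we take $|V|$ large enough for it to hold.

Let $X$ be the union of the fibers of $f$ which have at least two points. It is not empty, because $|V'|<|V|$. If two points of one fiber lie outside $B_s$, their images under $s$ lie in $X$. So at most $2|B_s|$ points of $X$ leave $X$ under $s$. By \eqref{mixing}, at least $|X|/2$ points leave on average. Therefore
\begin{equation}\label{fibers}
0<|X|\leq4\rho .
\end{equation}

\noindent $\bullet$ {\bf The short words move few points.}

\noindent If $w\in W_0$ moves $f(x)$, one of the four edges of the closed path which reads $w$ from $x$ is bad. Also $|V'\setminus f(V)|\leq|X|$. So in $V'$ we have
\begin{equation}\label{short}
\mathbb E_{w\in W_0}|\supp w|\leq4\rho+|X|\leq8\rho .
\end{equation}

\noindent $\bullet$ {\bf The long words move more points.}

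\noindent Let $\mu$ be the product of the counting measure on $V$ and the uniform probability on $W_{20}$. A pair $(x,w)$ defines a closed path $x=x_0,x_1,\dots,x_n=x$ in $V$, parametrized by $\gamma=\gamma_{20}$. For fixed $w$, each map $x\mapsto x_j$ is a bijection. Let $N$ be the number of edges of $\gamma$ whose image is bad. Half of the edges are horizontal, so $\int N\,d\mu=n\rho$.

Let $M$ be the number of vertices $j$ of $\gamma$ such that $f_s(x_j)=f_{s'}(x_j)\neq f(x_j)$, where $s$ and $s'$ are the letters read on leaving $j$ along its two edges. Let $\pi^a_x$ and $\pi^b_x$ be the distributions of $f_s(x)$ for $s$ uniform among the $a_\nu^{\pm1}$ and among the $b_\nu^{\pm1}$. Their mean is $\pi_x$. At each corner the two indices are independent, and the four pairs of signs occur at equally many corners. Hence
\[
\int M\,d\mu=n\sum_x\sum_{y\neq f(x)}\pi^a_x(y)\pi^b_x(y)\leq n\sum_x\sum_{y\neq f(x)}\pi_x(y)^2 .
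\]
Let $H=\{x:\theta(x)>1/10\}$, so that $|H|\leq10\rho$. A bad edge with one end in $H$ has its other end either outside $H$ or in $H$. So \eqref{mixing} gives $\sum_H\theta\leq\sum_{V\setminus H}\theta+20\lambda\rho$, that is, $\sum_H\theta\leq(\frac12+10\lambda)\rho$. Using \eqref{minimal} on $H$, we get
\[
\frac1n\int M\,d\mu\leq\frac23\sum_H\theta+\frac1{10}\sum_{V\setminus H}\theta\leq\Big(\frac{23}{60}+6\lambda\Big)\rho\leq\frac25\rho .
\]
Consequently
\begin{equation}\label{excess}
\int(N-2M)\,d\mu\geq n\rho/5 .
\end{equation}

Let $\Omega_1$ be the event that two edges of $\gamma$ without a common vertex both have bad images. Two such edges, starting at $j$ and $j'$ and reading $s$ and $s'$, are separated by a column or a row which neither of them crosses. Suppose it is a column, and fix all the indices except its index $\nu$. Since the two families of generators commute on $V$, we have $x_{j'}=x_j\,u\,a_\nu^{\pm1}u'$, where the words $u$, $u'$ and the letters $s$, $s'$ do not depend on $\nu$. By \eqref{mixing}, both edges are bad on a set of conditional measure at most $\lambda(|B_s|+|B_{s'}|)$. The mean of this bound is at most $4\lambda\rho$. Rows are treated in the same way. Summing over pairs of edges gives $\mu(\Omega_1)\leq2n^2\lambda\rho$.

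Let $\Omega_2$ be the event that the first edge is bad, so that $\mu(\Omega_2)\leq2\rho$. Let $\Omega$ be the event that $w$ moves $f(x)$. We claim that
\[
N-2M\leq 2\cdot\mathbf 1_\Omega+n\cdot\mathbf 1_{\Omega_1}+2\cdot\mathbf 1_{\Omega_2}.
\]
Outside $\Omega_1$ we have $N\leq2$, so it is enough to consider a pair outside $\Omega_1\cup\Omega_2$ with $N\geq1$. If $N=1$, then $w$ moves $f(x)$. If $N=2$, the two bad edges meet at a vertex $j\neq0$. Read $w$ in $V'$ from $f(x)$, forwards and backwards, as far as this vertex. We arrive at $f_s(x_j)$ and $f_{s'}(x_j)$. If these points are equal then $M=1$, and if they differ then $w$ moves $f(x)$. This proves the claim.

Integrating and using \eqref{excess}, we find $n\rho/5\leq2\mu(\Omega)+6\rho$, so $\mu(\Omega)\geq13\rho$. As $f$ is injective outside $X$, we conclude from \eqref{fibers} that in $V'$
\[
\mathbb E_{w\in W_{20}}|\supp w|\geq\mu(\Omega)-|X|\geq9\rho .
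\]
Since $\rho>0$, this and \eqref{short} contradict \eqref{rule}. Hence $G$ is not stable, and Theorem \ref{second} is proved.

\section{Discussion and examples}

The criterion of Theorem \ref{main} can be read from the graph with edge set $I$ and its exponents; the words themselves play no role. Let $u$ and $v$ be non-trivial elements, not proper powers, of finitely generated free groups $A$ and $A'$, and let $\alpha,\beta\geq1$.
\begin{itemize}
\item The amalgam $A*_{u^\alpha=v^\beta}A'$ is flexibly stable if and only if $\alpha=1$, or $\beta=1$, or $\alpha=\beta=2$. This covers all doubles along maximal cyclic subgroups, and all closed surfaces of negative Euler characteristic. For orientable surfaces our rate is weaker than the rate $\eps=O(\delta\log(1/\delta))$ of \cite{LLM}.
\item The extension $\langle A,t\mid t^{-1}u^\alpha t=u^{\pm\beta}\rangle$ is flexibly stable if and only if $\alpha=1$ or $\beta=1$.
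\end{itemize}

For stability the words do matter. The group of Theorem \ref{second} has the same graph and exponents as the free group obtained by taking the $w_i$ to be the letters of a basis. We have not classified the stable groups in $\Cc$, and we do not claim that the exponent in \eqref{rate} is sharp. This leaves two questions.
\begin{itemize}
\item {\bf Question 1}: Is there an algorithm which decides, from the presentation \eqref{G}, whether $G$ is stable?
\item {\bf Question 2}: For the hyperbolic groups in $\Cc$, can the exponent $1/(2k+3)$ be replaced by one which does not depend on the group?
\end{itemize}

\begin{thebibliography}{MMM}

\bibitem{AP} G. Arzhantseva, L. P\u aunescu, {\em Almost commuting permutations are near commuting permutations}, J. Funct. Anal. {\bf 269} (2015), 745--757.

\bibitem{AP2} G. Arzhantseva, L. P\u aunescu, {\em Constraint stability in permutations and action traces}, arXiv:2304.07656.

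\bibitem{BL} O. Becker, A. Lubotzky, {\em Group stability and Property (T)}, J. Funct. Anal. {\bf 278} (2020), 108298.

\bibitem{BLT} O. Becker, A. Lubotzky, A. Thom, {\em Stability and invariant random subgroups}, Duke Math. J. {\bf 168} (2019), 2207--2234.

\bibitem{BF} M. Bestvina, M. Feighn, {\em A combination theorem for negatively curved groups}, J. Differential Geom. {\bf 35} (1992), 85--101; addendum and correction, {\bf 43} (1996), 783--788.

\bibitem{CGG} J.-R. Chazottes, J.-M. Gambaudo, F. Gautero, {\em Tilings of the plane and Thurston semi-norm}, arXiv:1205.5118.

\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky, S. Mozes, {\em Locally testable codes with constant rate, distance, and locality}, Proc. 54th ACM Symposium on Theory of Computing (2022), 357--374.

\bibitem{ES} G. Elek, E. Szab\'o, {\em On sofic groups}, J. Group Theory {\bf 9} (2006), 161--171.

\bibitem{Gi} D. Gildenhuys, {\em Classification of soluble groups of cohomological dimension two}, Math. Z. {\bf 166} (1979), 21--25.

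\bibitem{GR} L. Glebsky, L. M. Rivera, {\em Almost solutions of equations in permutations}, Taiwanese J. Math. {\bf 13} (2009), 493--500.

\bibitem{I} A. Ioana, {\em Stability for product groups and property $(\tau)$}, J. Funct. Anal. {\bf 279} (2020), 108729.

\bibitem{KKL} T. Kaufman, D. Kazhdan, A. Lubotzky, {\em Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. {\bf 26} (2016), 250--287.

\bibitem{LL} N. Lazarovich, A. Levit, {\em Virtually free groups are stable in permutations}, arXiv:2103.05583.

\bibitem{LLM} N. Lazarovich, A. Levit, Y. Minsky, {\em Surface groups are flexibly stable}, J. Eur. Math. Soc. {\bf 27}; arXiv:1901.07182.

\bibitem{L1} G. Levitt, {\em On the automorphism group of generalized Baumslag--Solitar groups}, Geom. Topol. {\bf 11} (2007), 473--515.

\bibitem{L2} G. Levitt, {\em Quotients and subgroups of Baumslag--Solitar groups}, J. Group Theory {\bf 18} (2015), 1--43.

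\bibitem{LPS} A. Lubotzky, R. Phillips, P. Sarnak, {\em Ramanujan graphs}, Combinatorica {\bf 8} (1988), 261--277.

\bibitem{W} D. T. Wise, {\em Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. {\bf 51} (2000), 107--129.

\end{thebibliography}
\end{document}
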